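# Approximate representations and the growth of quantum invariants of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Witten's path integral predicts that the growth of the quantum invariants of a closed 3-manifold is governed by the unitary representations of its fundamental group. We prove an upper bound of this kind for every closed oriented 3-manifold and every compact simply connected simple Lie group $G$, with no hypothesis on the representation variety. At shifted level $r$, the Witten–Reshetikhin–Turaev invariant is at most a constant times the normalized Haar volume of the tuples in $G$ that satisfy the relations of the fundamental group to within $r^{-1/2}$. In particular it is $O(r^{\max(h^1-h^0)/2})$, where the maximum is taken over all flat connections. We deduce a lower bound for the rank of the fundamental group and a bound for the colored Jones polynomials of any link.

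## 1. Introduction

Ever since Witten [Wi] interpreted the Jones polynomial through Chern–Simons theory, and Reshetikhin and Turaev [RT] constructed the corresponding 3-manifold invariants, it has been expected that these combinatorial invariants are controlled in the limit by representations of the fundamental group. The volume conjecture is one form of this expectation. It motivated the work of Kim, Kim and Yoon [KKY], who describe the representations of a knot group by pseudo-hyperbolic structures and read their complex volumes from a diagram. In this paper we study the original form, where the root of unity is Witten's and the representations are unitary.

Let $Z_r(M)$ be the invariant of a closed oriented 3-manifold $M$ for a compact group $G$, where $r$ is the level plus the dual Coxeter number. For $\rho:\pi_1M\to G$ put $h^i(\rho)=\dim H^i(M;\operatorname{Ad}\rho)$. Stationary phase suggests that $\rho$ contributes a term of size $r^{(h^1-h^0)/2}$ ([FG], [J]). Andersen's growth rate conjecture [A1] is a precise version of this, using the generic values of $h^1-h^0$ on the components of the moduli space.

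Such asymptotics have been established for lens spaces and torus bundles [J], for Seifert manifolds (see [C] and its references), for classes of mapping tori ([A1], [AP]) and for fillings of the figure-eight knot [CM]. Approaches through Heegaard splittings and geometric quantization appear in [A2] and [De]. For a general manifold the difficulty is that the representation variety can be very singular. To our knowledge, the only general estimate has been the one by the Heegaard genus $g$, namely $|Z_r(M)|\le Cr^{(g-1)\dim G/2}$ ([Ga], [T2]). This estimate does not see the relations of $\pi_1M$.

We avoid analyzing the singularities by counting approximate representations. For any presentation $\pi_1M=\langle x_1,\dots,x_n\mid w_1,\dots,w_m\rangle$ we will prove that
$$
|Z_r(M)|\ \le\ C\,r^{(n-1)\dim G/2}\cdot\operatorname{Vol}\{x\in G^n:\ \|w_j(x)-1\|\le r^{-1/2}\text{ for all }j\}.
$$
The same holds when a link with fixed colors is inserted in $M$ (Theorem 5.1). The right side is $O(r^{\max(h^1-h^0)/2})$, and at a singular point it can be much smaller than this exponent suggests.

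The proof has two steps. A Heegaard splitting expresses $Z_r(M)$ as the inner product of two handlebody vectors. In Section 3 we show that only the part of each vector on which the relations of the other handlebody hold to within $r^{-1/2}$ matters. This uses unitarity and the fact that a crossing change costs a factor $1/r$, which is the principle behind Turaev's skein quantization [T1]. The analytic tool is Nelson's commutator method [N].

In Section 4 we bound the size of that part by a Haar volume. For fixed observables, convergence to Haar measure is familiar from the Yang–Mills measure on skein modules [BFK]. We need it at the scale $r^{-1/2}$, and we obtain it from the convergence of Drinfeld's associator. Consequences and examples are given in Sections 5 and 6.

Our result is an upper bound only, and we do not prove the equality in the growth rate conjecture. Positivity of the Hermitian form is essential, so the method does not reach the roots of unity of the volume conjecture.

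## 2. Preliminaries: approximate representations and unitary TQFT

Throughout, $G$ is a compact simply connected simple Lie group of dimension $d$, with Lie algebra $\mathfrak g$ and Haar probability measure $dx$. We fix a faithful unitary representation $V$ of $G$. Traces and Hilbert–Schmidt norms of group elements are taken in $V$.

We always assume that $r$ is large. The constants in $C$, $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on $G$, on the topological data and on fixed exponents $k,K$, but never on $r$.

### 2.1. Approximate representations

**Definition 2.1.** For a presentation $\pi=\langle x_1,\dots,x_n\mid w_1,\dots,w_m\rangle$ and $x\in G^n$, put
$$
e(x)=\sum_j\|w_j(x)-1\|^2,\qquad \nu(\varepsilon)=\operatorname{Vol}\{x: e(x)\le\varepsilon^2\},\qquad A_\pi(\varepsilon)=\varepsilon^{-(n-1)d}\,\nu(\varepsilon).
$$
We also write $I_k(t)=\int_{G^n}(1+t\,e(x))^{-k}dx$.

The function $e$ is real analytic and vanishes at the trivial representation. By resolution of singularities (see [AGV]),
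$$
\nu(\varepsilon)\asymp\varepsilon^{\lambda}|\log\varepsilon|^{b}\qquad(\varepsilon\to0)\tag{1}
$$
for a rational number $\lambda\ge0$ and an integer $b\ge 0$. Here $\lambda>0$ unless $e\equiv0$. In particular there is $D$ such that $\nu(2\varepsilon)\le D\nu(\varepsilon)$ for all $\varepsilon>0$.

**Lemma 2.2.**

(a) For $0<\varepsilon\le1$, the function $A_\pi$ is independent of the presentation up to bounded factors.

(b) If $4^k>D$, then $I_k(t)\lesssim\nu(t^{-1/2})$.

*Proof.* (a) It suffices to check the Tietze moves. The norm is bi-invariant, so adding a consequence of the relators changes $e$ by a bounded factor. By the doubling property, $\nu$ also changes by a bounded factor.

Now add a generator $y$ and a relator $y^{-1}w(x)$. By Fubini's theorem, the new volume lies between constant multiples of $\varepsilon^d\nu(\varepsilon/2)$ and $\varepsilon^d\nu(\varepsilon)$. The normalization of $A_\pi$ compensates for the factor $\varepsilon^d$.

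(b) A dyadic decomposition gives
$$I_k(t)\lesssim\sum_{j\ge0}4^{-jk}\nu(2^jt^{-1/2})\le\nu(t^{-1/2})\sum_{j\ge 0}(D4^{-k})^j.\qquad\square$$

### 2.2. The unitary TQFT

Let $\mathcal C_r$ be the modular category of $G$ at shifted level $r$. Each fixed representation of $G$ defines an object of $\mathcal C_r$ for large $r$. The twist on the simple object of highest weight $\mu$ is $\exp(\pi i\,C_\mu/r)$, where $C_\mu$ is the Casimir eigenvalue. The constituents of a tensor product in $\mathcal C_r$ are among the classical ones. The category is unitary [We].

We use the following standard properties of its TQFT [T2].

**(T1)** A closed surface with colored marked points has a finite-dimensional Hilbert space. A colored ribbon graph $\Gamma$ in $\Sigma\times[0,1]$ gives an operator $T(\Gamma)$ between such spaces. Stacking gives composition, and reflection gives the adjoint. Surface braids act unitarily. A morphism of $\mathcal C_r$ acts with norm at most its $C^*$-norm.

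**(T2)** A compact manifold $H$ with boundary $\Sigma$ gives a vector in the space $\mathcal H(\Sigma)$, and gluing gives the inner product up to a phase. We have $Z_r(S^3)\asymp r^{-d/2}$. The vector $v$ of a genus $g$ handlebody satisfies
$$\|v\|^2=Z_r(\#^gS^1\times S^2)=Z_r(S^3)^{1-g}\asymp r^{(g-1)d/2}.$$

**(T3)** Present $\#^gS^1\times S^2$ by surgery on a $0$-framed unlink. The invariant of a link in this manifold, divided by that of the empty link, can be computed in $S^3$. Each surgery circle is replaced by the projection of the strands passing through it onto their trivial isotypic part.

**Definition 2.3.** A *diagram* is a fixed ribbon graph in $\Sigma\times[0,1]$ whose edges are colored by fixed representations of $G$. Its coupons are colored, for each $r$, by morphisms of $\mathcal C_r$ whose norms are bounded in $r$.

**Lemma 2.4.**

(a) The operator of a diagram has norm $O(1)$.

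(b) If two diagrams differ by a crossing change or a twist, their operators differ by $r^{-1}T(\Gamma')$. Here $\Gamma'$ is a diagram obtained by replacing that crossing or twist with a coupon.

*Proof.* In general position a diagram is a composition of a fixed number of surface braids, coupons, cups and caps. A cup or cap colored by $U$ has norm $(\dim_qU)^{1/2}\le(\dim U)^{1/2}$. So (a) follows from (T1).

On fixed objects, the twist and the square of the braiding are unitary, with eigenvalues $1+O(1/r)$. Hence they differ from the identity by $O(1/r)$ in norm, which gives (b). $\square$

## 3. Localization along a Heegaard splitting

Let $M$ be a closed connected oriented 3-manifold. Let $L\subset M$ be a framed link, possibly empty, colored by fixed representations. Choose a Heegaard splitting of genus $g\ge1$, with surface $\Sigma$ and handlebodies $H_1,H_2$, and push $L$ into a collar of $\Sigma$. The handlebody vectors $v_1,v_2\in\mathcal H(\Sigma)$ satisfy
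$$|Z_r(M,L)|=|\langle v_1,T(L)v_2\rangle|.\tag{2}$$
Let $\alpha_1,\dots,\alpha_g$ and $\beta_1,\dots,\beta_g$ be complete systems of meridians of $H_1$ and $H_2$. By a *Heegaard curve* we mean one of these $2g$ curves with either orientation. It is colored by $V$ and framed by $\Sigma$. A bar denotes the opposite orientation.

### 3.1. The defect operators

Choose two nearby points on a Heegaard curve $\gamma$. They divide it into a long arc and a short arc. Orient both arcs from the same point to the other, so that the long arc follows $\gamma$. Push their interiors from $\Sigma\times\{1\}$ into $\Sigma\times[0,1]$. Define
$$a_\gamma=T(\text{long arc})-T(\text{short arc}).$$
This operator maps $\mathcal H(\Sigma)$ to the space of $\Sigma$ with two marked points. Expanding the product gives two $0$-framed unknots and two copies of the curve:
$$a_\gamma^*a_\gamma=2\dim_qV-T(\gamma)-T(\bar\gamma).\tag{3}$$

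**Definition 3.1.** We put
$$Q_1=r\sum_j a_{\alpha_j}^*a_{\alpha_j},\qquad Q_2=r\sum_j a_{\beta_j}^*a_{\beta_j},\qquad \Delta=1+Q_1+Q_2 .$$

The operators $Q_1$ and $Q_2$ are nonnegative. A meridian is a $0$-framed unknot in its own handlebody, so (3) gives
$$Q_1v_1=0,\qquad Q_2v_2=0.\tag{4}$$

### 3.2. Lassos

We need a Lie algebra which contains $Q_1$ and $Q_2$ and whose elements are dominated by $\Delta$.

**Definition 3.2.** Let $\Gamma$ be a closed diagram. A *lasso* on $\Gamma$ consists of a short subarc of an edge colored by $V$, together with a framed arc that has the same endpoints and is otherwise disjoint from $\Gamma$. We require the loop formed by the two arcs to be freely homotopic to a Heegaard curve.

The *difference* $\delta\Gamma$ is the diagram in which the subarc is replaced by the other arc, minus $\Gamma$. For two disjoint lassos, $\delta_1\delta_2\Gamma$ is the corresponding alternating sum of four diagrams.

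Let $\mathcal D$ be the linear span of all sequences of operators on $\mathcal H(\Sigma)$ of the forms
$$T(\Gamma)\qquad\text{and}\qquad r\,T(\delta_1\delta_2\Gamma).$$

The product $a_\gamma^*a_\gamma$ is the double difference of a small unknot with two lassos. Hence $Q_1$, $Q_2$, $\Delta$ and $T(L)$ all belong to $\mathcal D$.

**Lemma 3.3.** $\mathcal D$ is closed under commutators.

*Proof.* Consider $rT(\delta_1\delta_2\Gamma)$ and $rT(\delta_3\delta_4\Gamma')$. To compare their two products, move $\Gamma$ and its lassos vertically through $\Gamma'$ and its lassos. In general position this is a finite sequence of crossing changes, away from the coupons and the short subarcs. By Lemma 2.4(b), each of them contributes a factor $r^{-1}$ and a coupon.

If a lasso takes part in a crossing, only the terms that use this lasso contribute, and we regard it as part of the graph. A crossing involves at most two lassos, so the alternating sum over at least two lassos survives. After expanding any further differences, the contribution is a finite sum of terms $\pm r^2\cdot r^{-1}T(\delta\delta'\Gamma'')$. These lie in $\mathcal D$.

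If one of the two factors is of the form $T(\Gamma)$, the factor $r^{-1}$ already cancels any factor $r$. The commutator is then a combination of operators of diagrams. $\square$

**Lemma 3.4.** For every $X\in\mathcal D$, the norm of $\Delta^{-1/2}X\Delta^{-1/2}$ is bounded in $r$.

*Proof.* For $X=T(\Gamma)$ this follows from Lemma 2.4(a) and $\Delta\ge1$. Let $X=rT(\delta_1\delta_2\Gamma)$.

Homotope the first lasso, fixing its endpoints, to the following position. It runs down one side of a narrow band to a level below everything else, follows the long arc of a Heegaard curve $\gamma$, and returns along the other side of the band. Move the second lasso in the same way to a level above everything else.

These moves consist of isotopies and finitely many crossing changes and twists. By Lemma 2.4 they change $X$ by an operator of norm $O(1)$.

In the terms that do not use a lasso, pull the short subarc along the corresponding band by an isotopy. The alternating sum now factors, and we obtain
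$$X=r\,a_{\gamma'}^*\,B\,a_\gamma+O(1),$$
where $B$ is the operator of a diagram with endpoints. We have $\|B\|=O(1)$, and $r\|a_\gamma u\|^2\le\|\Delta^{1/2}u\|^2$ for every vector $u$. The same inequality holds for $\gamma'$, and the lemma follows. $\square$

### 3.3. The localization estimate

**Definition 3.5.** A sequence of operators $B$ has *order* $n\in\mathbb Z$ if, for each $s\in\mathbb Z+\frac12$, the norm of $\Delta^sB\Delta^{-s-n}$ is bounded in $r$.

Orders add under composition, and $\Delta^{-1}$ has order $-1$.

**Lemma 3.6.** Every $X\in\mathcal D$ has order $1$.

*Proof.* Put $X_s=\Delta^sX\Delta^{-s-1}$. The case $s=-\frac12$ is Lemma 3.4. We have
$$X_{s+1}=X_s+[\Delta,X]_s\,\Delta^{-1},\qquad X_{s-1}=X_s-\Delta^{-1}[\Delta,X]_s .$$
Since $[\Delta,X]\in\mathcal D$, the claim follows by induction in both directions, for all $X\in\mathcal D$ at once. $\square$

**Proposition 3.7.** For every positive integer $K$,
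$$|Z_r(M,L)|\ \lesssim\ \|(1+Q_2)^{-K}v_1\|\cdot\|(1+Q_1)^{-K}v_2\|.$$

*Proof.* Consider products whose factors are elements of $\mathcal D$ or $\Delta^{-1}$. The *weight* of such a product is the number of factors of the first kind minus the number of the second kind. Let $\mathcal W_n$ be the span of the products of weight at most $n$. By Lemma 3.6, its elements have order $n$.

The commutator with $Q_2$ preserves $\mathcal W_n$. This follows from Lemma 3.3 and the identity $[Q_2,\Delta^{-1}]=-\Delta^{-1}[Q_2,\Delta]\Delta^{-1}$.

For $B\in\mathcal W_n$, equation (4) gives
$$
\langle v_1,Bv_2\rangle=\langle v_1,(1+Q_1+Q_2)\Delta^{-1}Bv_2\rangle=\big\langle v_1,\big(\Delta^{-1}B+[Q_2,\Delta^{-1}B]\big)v_2\big\rangle .
$$
The operator on the right lies in $\mathcal W_{n-1}$. Starting from $T(L)\in\mathcal W_1$ and repeating, we may replace $T(L)$ in (2) by an operator $B$ of order $-2K-1$. Then $\Delta^{K+1/2}B\Delta^{K+1/2}$ is bounded, so
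$$|Z_r(M,L)|\lesssim\|\Delta^{-K-1/2}v_1\|\cdot\|\Delta^{-K-1/2}v_2\|.$$

Finally, $(1+Q_i)^K$ has order $K$, so $\Delta^{-K-1/2}(1+Q_i)^K\Delta^{1/2}$ is bounded. Since $\Delta\ge1$, this gives
$$\|\Delta^{-K-1/2}u\|\lesssim\|(1+Q_i)^{-K}u\|$$
for every vector $u$ and for $i=1,2$. $\square$

## 4. The handlebody vector and Haar measure

We now estimate the first factor in Proposition 3.7. The second is symmetric.

The double of $H_1$ is $\#^gS^1\times S^2$. Draw the link $\beta_1\cup\dots\cup\beta_g$ in its surgery picture. Let $w_1,\dots,w_g$ be the words, possibly unreduced, that record the passages of the curves through the surgery circles. They present $\pi_1M$. In this section $e$ and $I_k$ refer to this presentation.

### 4.1. A convergent expansion

Let $F(y_1,\dots,y_g)$ be a polynomial in the functions $\operatorname{tr}y_j^{\pm1}$ on $G_{\mathbb C}^g$. Let $\widehat F$ be the same polynomial in the commuting operators $T(\beta_j)$ and $T(\bar\beta_j)$. Fix a basis of $\mathfrak g$.

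**Definition 4.1.** An *insertion* $\sigma$ of order $|\sigma|=n$ is a way of placing $2n$ factors $\exp(t_1\xi_1),\dots,\exp(t_{2n}\xi_{2n})$ among the letters of $w_1,\dots,w_g$, where the $\xi_i$ are basis vectors. It gives a point $w^\sigma(x,t)\in G_{\mathbb C}^g$. We put
$$\partial_\sigma F(x)=\frac{\partial^{2n}}{\partial t_1\cdots\partial t_{2n}}\Big|_{t=0}F(w^\sigma(x,t)).$$

We use Drinfeld's theorem in the following form ([Dr]; see also [LM] and [K, Chapters XIX and XX]). Over $\mathbb C[[\hbar]]$, the ribbon category of finite-rank modules of the quantum group is equivalent to the category of $\mathfrak g$-modules with braiding given by $e^{\hbar\Omega/2}$ and with the Knizhnik–Zamolodchikov associator. Here $\Omega\in\mathfrak g\otimes\mathfrak g$ is the Casimir tensor.

**Lemma 4.2.** There are constants $c,C>0$ and complex numbers $c_\sigma$, with $\sum_{|\sigma|=n}|c_\sigma|\le C^{n+1}$, such that the following holds. If $F$ has degree at most $N$ and $N^2\le cr$, then
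$$
\frac{\langle v_1,\widehat Fv_1\rangle}{\|v_1\|^2}=\sum_{n\ge0}\Big(\frac{2\pi i}{r}\Big)^n\sum_{|\sigma|=n}c_\sigma\int_{G^g}\partial_\sigma F(x)\,dx .\tag{5}
$$

*Proof.* By linearity we may assume that $F$ is a monomial. Then each $\beta_j$ is colored by a tensor product $U_j$ of copies of $V$ and $V^*$. By (T3), the left side of (5) is the evaluation of a fixed link diagram with $g$ projections inserted.

We first show that this is a value of a meromorphic function. Each projection acts on a product $W$ of $O(N)$ copies of $V$ and $V^*$. The nontrivial classical constituents $\mu$ of $W$ satisfy $0<C_\mu\lesssim N^2$. In terms of the twist $\theta_W$, the projection is
$$\prod_{\mu\ne0}\frac{\theta_W-e^{\hbar C_\mu/2}}{1-e^{\hbar C_\mu/2}} .$$
This formula holds for formal $\hbar$. It also holds in $\mathcal C_r$, with $\hbar=2\pi i/r$, because for small $c$ no denominator vanishes there. Powers of $\theta_W$ are full twists, and quantum invariants of links in $S^3$ are entire functions of $\hbar$. Hence the left side of (5) equals $f(2\pi i/r)$ for a meromorphic function $f$. The expansion of $f$ at $0$ is the formal evaluation of the same diagram.

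We compute this expansion in Drinfeld's category. There each projection is the classical one, namely the integral over $G$ of the action on $W$. The remaining ingredients are a fixed number of braidings, twists, associators and corrections to the duality maps. Each is a universal series whose coefficient of $\hbar^n$ is a combination of products of $2n$ basis vectors of $\mathfrak g$, acting on the strands.

In each series, the sum of the absolute values of these coefficients is at most $C^{n+1}$. For braidings and twists this is clear. The associator is the connection matrix of $Y'=(A/z+B/(z-1))Y$, which is analytic near $A=B=0$ in any Banach algebra. We apply this to the free algebra on $A,B$ with the $\ell^1$-norm. The duality corrections are obtained from the associator by contraction and inversion, and these operations preserve such bounds.

Multiply the series together and take the traces in the $U_j$. The trace of a word with Lie algebra elements inserted is the corresponding derivative of the character. We obtain
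$$f(\hbar)=\sum_n\hbar^n\sum_{|\sigma|=n}c_\sigma\int\partial_\sigma F\,dx$$
as formal series, with $c_\sigma$ independent of the colors and bounded as stated.

Since $|\partial_\sigma F|\le(\dim V)^N(CN)^{2n}$, this series converges in a disc of radius $c'/N^2$, where $c'>0$ is independent of $F$ and $N$. It therefore equals $f$ on that disc. For small $c$ the disc contains $2\pi i/r$. $\square$

### 4.2. A peaked polynomial

Define the holomorphic function
$$E(y)=\sum_j\operatorname{tr}(2-y_j-y_j^{-1})=\sum_j\operatorname{tr}\big((y_j-1)(y_j^{-1}-1)\big).$$
Then $E(w(x))=e(x)$ for $x\in G^g$. By (3),
$$\widehat E=r^{-1}Q_2+2g(\dim V-\dim_qV),\tag{6}$$
and the last term is nonnegative and $O(r^{-2})$. Put $\kappa=16g\dim V$. The values of $e$ and the spectrum of $\widehat E$ lie in $[0,\kappa/4]$.

For positive integers $k$ and $N$, define
$$P_N(z)=\Big(\frac{\sin N\phi}{N\sin\phi}\Big)^{2k},\qquad z=\kappa\sin^2\phi .$$
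This is a polynomial in $z$ of degree $k(N-1)$. It is nonnegative on $[0,\kappa]$, and at least $(\sin1)^{2k}$ on $[0,N^{-2}]$.

**Lemma 4.3.** There is $C$, independent of $N$ and $n$, such that for $|\sigma|=n$ and $x\in G^g$,
$$|\partial_\sigma(P_N\circ E)(x)|\le C^{n+1}N^{2n}\,(1+N^2e(x))^{-k}.$$

*Proof.* We apply Cauchy's estimate on the polydisc $|t_i|\le1/N$. Put
$$z_0=e(x),\qquad z=E(w^\sigma(x,t))=\kappa\sin^2\phi,\qquad s=\frac{\sin N\phi}{N\sin\phi}.$$
It suffices to show that on the polydisc
$$(1+N\sqrt{z_0})\,|s|\le C^{n+1}.\tag{7}$$
The number $s$ is an average of exponentials $e^{ij\phi}$ with $|j|<N$, so $|s|\le e^{N|\operatorname{Im}\phi|}$. Also, the matrices $w_j^\sigma(x,t)^{\pm1}$ differ from the unitary matrices $w_j(x)^{\pm1}$ by at most $e^{Cn/N}-1$ in operator norm.

Suppose first that $n\le c_0N$, where $c_0$ is a small constant, and put $\eta=n/N$. The second formula for $E$ gives
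$$|z-z_0|\le C(\eta\sqrt{z_0}+\eta^2).$$
Choose the square root with $\operatorname{Re}\sqrt z\ge0$. Then $|\sqrt z+\sqrt{z_0}|$ is at least $\sqrt{z_0}$ and at least $|\sqrt z-\sqrt{z_0}|$. It follows that $|\sqrt z-\sqrt{z_0}|\le C\eta$.

For small $c_0$ we have $|\sqrt{z/\kappa}|\le3/4$, where $\arcsin$ is Lipschitz. So $N|\operatorname{Im}\phi|\le Cn$, and
$$(1+N|\sin\phi|)\,|s|=|s|+|\sin N\phi|\le2e^{Cn}.$$
Moreover $1+N\sqrt{z_0}\le C(1+n)(1+N|\sin\phi|)$. This proves (7) in the first case.

Suppose next that $n>c_0N$. Then $|e^{\pm i\phi}|\le1+2|\sin\phi|\le Ce^{Cn/N}$, so $|s|\le C^Ne^{Cn}$. Since $N<n/c_0$ and $z_0$ is bounded, (7) holds in this case too. $\square$

**Proposition 4.4.** For every positive integer $k$,
$$\langle v_1,(1+Q_2)^{-k-1}v_1\rangle\ \lesssim\ \|v_1\|^2\,I_k(r).$$

*Proof.* Let $m_r$ be the spectral probability measure of $\widehat E$ in the vector $v_1/\|v_1\|$. By Lemmas 4.2 and 4.3, there is $c\in(0,1)$ such that for $1\le N\le c\sqrt r$,
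$$
m_r[0,N^{-2}]\ \lesssim\ \int P_N\,dm_r\ \lesssim\ I_k(N^2)\sum_{n\ge0}(CN^2/r)^n\ \lesssim\ I_k(N^2).
$$

We have $I_k(t/a)\le a^kI_k(t)$ for $a\ge1$. Taking $N=\max(1,\lfloor c\sqrt t\rfloor)$, we get
$$m_r[0,1/t]\lesssim I_k(t)$$
for $1\le t\le r$. The same holds for $0<t<1$, where $I_k(t)$ is bounded below.

By (6), $(1+Q_2)^{-k-1}\lesssim(1+r\widehat E)^{-k-1}$. Finally,
$$
\int(1+rz)^{-k-1}dm_r(z)\lesssim\sum_{j\ge0}2^{-j(k+1)}\,m_r[0,2^j/r]\lesssim\sum_{j\ge0}2^{-j(k+1)}2^{jk}I_k(r)\lesssim I_k(r).\qquad\square
$$

## 5. The growth rate

The two propositions together give the main result.

**Theorem 5.1.** Let $G$ be a compact simply connected simple Lie group. Let $M$ be a closed connected oriented 3-manifold with fundamental group $\pi$, and let $L\subset M$ be a framed link with fixed colors, possibly empty. There is a constant $C$ such that, for all large $r$,
$$|Z_r(M,L)|\le C\,A_\pi(r^{-1/2}).$$

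*Proof.* The Heegaard splitting gives two presentations of $\pi$ with $g$ generators, one from each handlebody. Choose $k$ large enough for Lemma 2.2(b) to apply to both, and choose $K$ with $2K\ge k+1$. By Proposition 4.4, (T2) and Lemma 2.2,
$$\|(1+Q_2)^{-K}v_1\|^2\lesssim r^{(g-1)d/2}\,\nu(r^{-1/2})\asymp A_\pi(r^{-1/2}).$$
Exchanging the handlebodies gives the same bound for $\|(1+Q_1)^{-K}v_2\|^2$. Now apply Proposition 3.7. $\square$

By (1), for any presentation with $n$ generators the bound takes the form
$$|Z_r(M,L)|\lesssim r^{((n-1)d-\lambda)/2}(\log r)^b.\tag{8}$$

**Corollary 5.2.** Let $\delta(M)$ be the maximum of $h^1(\rho)-h^0(\rho)$ over all $\rho:\pi_1M\to G$. Then
$$|Z_r(M,L)|=O(r^{\delta(M)/2}).$$

*Proof.* Consider the relator map $G^n\to G^m$ at a representation $\rho$. The kernel of its differential is the space of cocycles, which has dimension $h^1+d-h^0$. So the rank of the differential is
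$$p=(n-1)d-(h^1-h^0)\ \ge\ (n-1)d-\delta(M).$$
Near $\rho$, we can complete $p$ components of the relator map to local coordinates. In that neighborhood the set $\{e\le\varepsilon^2\}$ has volume $O(\varepsilon^p)$.

Finitely many such neighborhoods cover the compact set $\operatorname{Hom}(\pi,G)$, and $e$ is bounded below outside them. Hence $A_\pi(\varepsilon)\lesssim\varepsilon^{-\delta(M)}$. $\square$

**Remark 5.3.** When the maximum $\delta(M)$ is a generic value on some component, Corollary 5.2 is the upper bound predicted by the growth rate conjecture. Otherwise it is weaker than that prediction, and (8) may improve on it, as Example 6.3 shows.

**Corollary 5.4.** Let $M$ be an integral homology sphere. If $Z_r(M)/Z_r(S^3)$ is unbounded, then $\pi_1M$ has a nontrivial representation in $G$.

*Proof.* Otherwise $\delta(M)=-d$, and Corollary 5.2 gives $|Z_r(M)|\lesssim r^{-d/2}\asymp Z_r(S^3)$. $\square$

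**Corollary 5.5.** If $\pi_1M$ is generated by $n$ elements, then
$$\limsup_{r\to\infty}\frac{\log|Z_r(M)|}{\log r}\le\frac{(n-1)d}{2}.$$
The inequality is strict unless $\pi_1M$ is free of rank $n$.

*Proof.* Apply (8) to a finite presentation on these generators. The group $G$ contains a free group of rank $n$, so a nontrivial relator does not vanish identically on $G^n$. In that case $\lambda>0$. $\square$

**Remark 5.6.** At a fixed level, the Heegaard genus bound from quantum invariants can exceed the rank of the fundamental group [Wo]. Corollary 5.5 shows that in the limit of large level it becomes a bound on the rank.

We finish with links in $S^3$. For a coloring $\mu$ of a link $L$ by simple objects of $\mathcal C_r$, let $J_\mu(L)$ be its quantum invariant, normalized so that the unknot gives the quantum dimension. For $G=\mathrm{SU}(2)$ these are the colored Jones polynomials at $e^{2\pi i/r}$, with all colors less than $r$.

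**Corollary 5.7.** Let $N$ be the exterior of a link $L\subset S^3$. Let $\delta(N)$ be the maximum of $\dim H^1(N;\operatorname{Ad}\rho)-\dim H^0(N;\operatorname{Ad}\rho)$ over all $\rho:\pi_1N\to G$. Then
$$\sum_\mu|J_\mu(L)|^2=O(r^{\,d+\delta(N)}).$$

*Proof.* The colored solid tori form an orthonormal basis of the torus space. So the double $DN$ satisfies
$$|Z_r(DN)|=Z_r(S^3)^2\sum_\mu|J_\mu(L)|^2.$$
By Corollary 5.2 it suffices to show that $\delta(DN)\le2\delta(N)$.

Let $\rho$ be a representation of $\pi_1DN$, with restrictions $\rho_1,\rho_2$ to the two halves. The Mayer–Vietoris sequence gives
$$(h^1-h^0)(DN,\rho)=\sum_{i=1,2}(h^1-h^0)(N,\rho_i)+h^0(\partial N)-p,$$
where $p$ is the rank of $H^1(N,\rho_1)\oplus H^1(N,\rho_2)\to H^1(\partial N)$. By Poincaré duality, each summand has a half-dimensional image. Since $\partial N$ consists of tori, $p\ge\frac12h^1(\partial N)=h^0(\partial N)$. $\square$

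## 6. Examples

**Example 6.1 (free groups).** For $M=\#^nS^1\times S^2$, including $S^3$ when $n=0$, we have $A_\pi(\varepsilon)=\varepsilon^{-(n-1)d}$. By (T2), Theorem 5.1 is sharp for every $G$.

**Example 6.2 (nondegenerate manifolds).** Suppose that $h^1(\rho)=0$ for all $\rho$. Then $Z_r(M)$ is bounded, whatever the Heegaard genus of $M$. For a lens space and $G=\mathrm{SU}(2)$, every representation has $h^0\ge1$, and we get $O(r^{-1/2})$. This is the power appearing in the formulas of [J].

**Example 6.3 (the 3-torus).** Let $G=\mathrm{SU}(2)$ and $M=T^3$, so that $|Z_r(M)|=r-1$. At the trivial representation $h^1-h^0=6$, so Corollary 5.2 gives only $O(r^3)$. Theorem 5.1 gives the true order.

Write the three generators as unit quaternions with imaginary parts $u_1,u_2,u_3$. The relations hold to within $\varepsilon$ only if $|u_i\times u_j|\lesssim\varepsilon$ for all $i,j$. Suppose that $s=|u_1|$ is the largest of the three lengths. Then $u_2$ and $u_3$ have length at most $s$ and lie within $C\varepsilon/s$ of the line $\mathbb Ru_1$. Each of the two corresponding generators is therefore confined to a set of measure $O(\varepsilon^2/s)$.

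The function $s^{-2}$ is integrable on $\mathrm{SU}(2)$, so $\nu(\varepsilon)\lesssim\varepsilon^4$. Hence $A_\pi(r^{-1/2})\lesssim r^3\cdot r^{-2}=r$.
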